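# Tracy–Widom universality and the optimal rate of strong convergence for polynomials in Wigner matrices

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $P$ be any self-adjoint noncommutative polynomial with matrix coefficients, evaluated at independent $N\times N$ Wigner matrices. We prove that its eigenvalues lie within $O(N^{-2/3})$ of the limiting spectrum, which is the optimal rate in the Haagerup–Thorbjørnsen theorem. We also prove that every spectral edge at which the limiting Cauchy transform is finite is a square-root edge. The eigenvalues there converge to a finite superposition of rescaled Airy processes. No flatness, stability or genericity assumption is made.

## 1. Introduction

Diaz, Mingo and Belinschi [DMB] computed the global fluctuations of block Gaussian matrices $\sum A_i\otimes X_i$ and, by linearization, of polynomials in GUE matrices. Their formula describes the resolvent away from the limiting spectrum. We study the fluctuations at the boundary of the spectrum.

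### Setting

Let $X_i=N^{-1/2}\sum_\alpha\xi_{i\alpha}e_\alpha$ for $1\le i\le r$. The $\xi_{i\alpha}$ are independent real variables with mean $0$, variance $1$ and all moments finite, whose law depends only on $i$. With $\mathsf E_{ab}$ the matrix units and $a<b$, the matrices $e_\alpha$ are:

- in the *complex case*, $\mathsf E_{aa}$, $(\mathsf E_{ab}+\mathsf E_{ba})/\sqrt2$ and $\mathrm i(\mathsf E_{ab}-\mathsf E_{ba})/\sqrt2$;
- in the *real case*, $\sqrt2\,\mathsf E_{aa}$ and $\mathsf E_{ab}+\mathsf E_{ba}$.

Gaussian variables give the GUE and the GOE.

Let $s_i=\ell_i+\ell_i^*$ be the free semicircular family on the full Fock space, where $\ell_i^*\ell_j=\delta_{ij}$, and let $\tau$ be the vacuum trace. A *matrix polynomial* is a matrix over $\mathbb C\langle x\rangle=\mathbb C\langle x_1,\dots,x_r\rangle$, where $x_i^*=x_i$. For a self-adjoint matrix polynomial $P$, let $\mu$ be the spectral measure of $P(s)$ with respect to $\operatorname{Tr}\otimes\tau$.

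A *right edge* is a point $E\in\operatorname{spec}P(s)$ such that $(E,E+\delta)$ misses the spectrum for some $\delta\in(0,1)$. Left edges are treated by passing to $-P$. We call $E$ **soft** if
$$\int\frac{d\mu(t)}{|E-t|}<\infty .$$
This holds, for example, if $\mu$ has a bounded density near $E$. We write $\lambda_1\ge\lambda_2\ge\cdots$ for the eigenvalues of $P(X)$ in $(-\infty,E+\delta/2]$.

The Airy$_\beta$ process $\mathfrak a_1>\mathfrak a_2>\cdots$ is normalized to have density asymptotic to $\sqrt{|x|}/\pi$ at $-\infty$. Its top point has the Tracy–Widom law $\mathrm{TW}_\beta$.

### Previous results

Haagerup and Thorbjørnsen [HT] proved that $\|P(X)\|\to\|P(s)\|$ for the GUE, and Anderson [And] extended this to Wigner matrices. For general GUE polynomials, the upper bound on $\|P(X)\|-\|P(s)\|$ was improved to $N^{-1/4}$ in [CGP] and to $N^{-1/2+o(1)}$ in [Par, CGV]. To my knowledge this is the best general rate so far. Fronk, Krüger and Nemish [FKN] obtained $N^{-2/3+o(1)}$, and classified the edges, for scalar polynomials of degree two.

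Tracy–Widom limits were known for special families. These include small perturbations of a Gaussian matrix [FG], products of Ginibre matrices [LWZ], and correlated matrices with a nondegenerate (flat) covariance [AEKS]. Linearizations of polynomials are not flat.

In the bulk, Erdős, Krüger and Nemish [EKN] proved a local law under stability assumptions. Guionnet, Huang and Wang [GHW] recently proved bulk universality for noncomposite scalar polynomials, outside a finite set of energies. They leave open the edges, and the independence of superposed processes.

### New results

**Theorem A (optimal rate).** For every self-adjoint matrix polynomial $P$ and every $p>0$ there is $C$ such that, for all $K\ge1$,
$$\limsup_{N\to\infty}\ \mathbb P\Big(\operatorname{spec}P(X)\not\subset\operatorname{spec}P(s)+N^{-2/3}[-K,K]\Big)\le CK^{-p}.$$
For the GUE, $N^{2/3}(\|q(X)\|-\|q(s)\|)$ is tight for every matrix polynomial $q$.

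**Theorem B (edge universality).** Let $E$ be a right edge of a self-adjoint matrix polynomial $P$.

(i) Suppose $E$ is soft. There are $\beta_1,\dots,\beta_m\in\{1,2,4\}$, with $m\ge1$, and nonempty finite lists $(c_{jl})_l$ of positive numbers with the following property. Let $\mathfrak a^{(1)},\dots,\mathfrak a^{(m)}$ be independent Airy$_{\beta_j}$ processes. Then $(N^{2/3}(\lambda_k-E))_{k\ge1}$ converges, in finite-dimensional distributions, to the decreasing rearrangement of the multiset
$$\big\{c_{jl}\,\mathfrak a^{(j)}_k\big\}_{j,l,k}.$$
The constants do not depend on the laws of the $\xi_{i\alpha}$. In the complex case every $\beta_j$ equals $2$. Moreover
$$\mu([E-t,E])\sim\frac{2}{3\pi}\sum_{j,l}c_{jl}^{-3/2}\;t^{3/2}\qquad(t\downarrow0).\tag{1.1}$$

(ii) Suppose $E$ is not soft and the $X_i$ are GUE. Then $\mathbb P(\lambda_1\ge E-N^{-2/3-c})\to1$ for some $c>0$. In particular, the convergence in (i) fails.

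The example $P=x_1^2$, $E=4$ shows that superpositions occur. The example $P=-x_1^2$, $E=0$ is not soft. We do not identify the local statistics at edges that are not soft.

**Corollary C.**

(i) *Block matrices.* Let $P=A_0+\sum A_ix_i$ with arbitrary Hermitian coefficients, and let $E=\max\operatorname{spec}P(s)$. Assume that $A_0-E,A_1,\dots,A_r$ have no common null vector (such a vector merely splits off a constant block). Then $E$ is soft, so Theorem B(i) applies.

(ii) *Scalar polynomials.* Let $P=P^*\in\mathbb C\langle x\rangle$ be nonconstant, with real coefficients in the real case. Let $E$ be a right edge such that $P-E$ is not a product of two nonconstant polynomials. Then $\mu([E-t,E])\sim\frac2{3\pi}(t/c)^{3/2}$ for some $c>0$, and
$$c^{-1}N^{2/3}(\lambda_1-E)\Longrightarrow \mathrm{TW}_\beta,$$
with $\beta=2$ in the complex case and $\beta=1$ in the real case.

The hypothesis of (ii) holds whenever the top-degree part of $P$ does not factor. By [Vol, Corollary 3.3], it also holds at every nonzero edge of every homogeneous polynomial that is not a proper power. Examples are $x_1x_2+x_2x_1$ and $x_1x_2x_1$.

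### Method and external inputs

Sections 2 and 3 reduce an arbitrary edge to finitely many linear models in a normal form. Section 4 shows that strong convergence alone forces quantum unique ergodicity for their edge eigenvectors. These are the main new ideas. Sections 5 and 6 derive microscopic loop equations. The scheme of combining loop equations with an eigenvector estimate is from [BH, GHW].

A *pencil* is a matrix polynomial $L=A_0+\sum_{i\ge1}A_ix_i$. For a subspace $V$ put $LV=A_0V+\dots+A_rV$. For a Hermitian pencil put
$$\eta(B)=\sum_{i\ge1}A_iBA_i,\qquad m(z)=(\mathrm{id}\otimes\tau)(L(s)-z)^{-1}.$$
We use the following results.

**(F1)** [And] For every matrix polynomial $q$, $\|q(X)\|\to\|q(s)\|$ in probability. By polynomial approximation, this extends to expressions involving continuous functional calculus, and spectra of self-adjoint expressions converge in Hausdorff distance.

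**(F2)** [HRS] For $\operatorname{Im}z>0$, $m(z)$ is the unique solution of $(A_0-z-\eta(m))m=1$ with $\operatorname{Im}m>0$.

**(F3)** [MSY] If a square pencil $K$ is full, equivalently $\dim KV\ge\dim V$ for all $V$, then $K(s)$ is injective with dense range.

**(F4)** [SS] The Cauchy transform of a self-adjoint matrix polynomial in $s$ is algebraic. In particular, there are finitely many edges.

**(F5)** [BH, §1.1] Let $\beta>0$ be rational. Let $Y$ be a random Nevanlinna function with integer-valued representing measure, whose values have all moments, and set $Y(\bar w)=\overline{Y(w)}$. Suppose that for all $n\ge0$ and all nonreal $w,w_1,\dots,w_n$,
$$\mathbb E\Big[\Big(Y(w)^2-w+\big(\tfrac2\beta-1\big)Y'(w)\Big)\prod_lY(w_l)+\tfrac2\beta\sum_l\partial_{w_l}\frac{Y(w)-Y(w_l)}{w-w_l}\prod_{k\ne l}Y(w_k)\Big]=0.$$
Then the configuration of poles of $Y$ is the Airy$_\beta$ process.

Two further results, from [CGP] and [Coh], are stated where they are used in Section 7.

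## 2. Factorization

Call a Hermitian pencil $L$ of size $d$ *stable* if $L\neq0$ and $\dim LV>\dim V$ for every subspace $V\ne0,\mathbb C^d$. This is the usual notion from quiver representations. It implies $L\mathbb C^d=\mathbb C^d$.

**Lemma 2.1 (linearization).** For every self-adjoint matrix polynomial $q$ we can write $q\oplus\Sigma=U^*LU$. Here $\Sigma$ is a constant real symmetric involution, $L$ is a Hermitian pencil, and $U$ is invertible over $\mathbb C\langle x\rangle$.

*Proof.* If $\deg q=k\ge2$, write $q=q'+a^*b+b^*a$, with $a$ linear and $b,q'$ of degree less than $k$. The unipotent substitution $(v,y,y')\mapsto(v,y+bv,y'+av)$ shows that
$$q\oplus\begin{pmatrix}0&-1\\-1&0\end{pmatrix}\quad\text{is congruent to}\quad\begin{pmatrix}q'&a^*&b^*\\a&0&-1\\b&-1&0\end{pmatrix}.$$
The latter has smaller degree. Iterate. ∎

**Proposition 2.2.** For every self-adjoint matrix polynomial $q$ we can write
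$$q\oplus\Sigma=Q^*LQ,$$
where $\Sigma$ is as above, $L$ is a direct sum of stable Hermitian pencils, and $Q$ is a possibly rectangular matrix polynomial such that $Q(s)$ has dense range.

*Proof.* By Lemma 2.1 we may assume that $q$ is a pencil of size $d$. We induct on $d$, with $\Sigma$ empty. A common null vector of the coefficients can be deleted, so suppose there is none and that $q$ is not stable.

Choose a minimal nonzero subspace $V$ with $\dim qV\le\dim V$. It is proper. Minimality, or the absence of null vectors if $\dim V=1$, gives $\dim qV=\dim V$. The restriction $K:V\to qV$ of $q$ then satisfies the hypothesis of (F3).

Let $V^\sharp=(qV)^\perp$ and $V_0=V\cap V^\sharp$. The orthogonal projection $qV\to V$ has range $V\ominus V_0$. So its kernel $qV\cap V^\perp$ has dimension $\dim V_0$. This kernel contains $qV_0$, because the coefficients are Hermitian. By minimality, $V_0=0$ or $V_0=V$.

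If $V_0=0$, then $q$ is congruent to the direct sum of its compressions to $V$ and $V^\sharp$, and induction applies.

If $V\subset V^\sharp$, decompose $\mathbb C^d=V\oplus(V^\sharp\ominus V)\oplus qV$. Then
$$q=\begin{pmatrix}0&0&K^*\\0&q'&B^*\\K&B&C\end{pmatrix}=Q^*\left(q'\oplus\begin{pmatrix}0&1\\1&0\end{pmatrix}\right)Q,\qquad Q=\begin{pmatrix}0&1&0\\0&0&1\\K&B&C/2\end{pmatrix}.$$
By (F3), $Q(s)$ has dense range. The constant block is congruent to a direct sum of the stable pencils $\pm1$. Apply induction to $q'$. ∎

## 3. A normal form at the edge

For a tuple $T$ of $d\times d$ matrices define
$$J_T=1+\sum T_i^2+\sum T_ix_i,\qquad \mathcal C_T(B)=\sum T_iBT_i^*.$$
Write $\operatorname{spr}T$ for the spectral radius of $\mathcal C_T$. As in Lehner's work [Leh], we use the factorization
$$J_T(s)=\Big(1+\sum T_i\otimes\ell_i^*\Big)\Big(1+\sum T_i\otimes\ell_i\Big).\tag{3.1}$$

Let $L$ be a Hermitian pencil. Put $m=m(z)$, $T_i=mA_i$ and $F=(\mathrm{id}\otimes\tau)|L(s)-z|^{-2}>0$. The equation in (F2) and its imaginary part give
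$$L-z=m^{-1}J_T,\qquad F=mm^*+\mathcal C_T(F).\tag{3.2}$$
By continuity, these identities also hold for real $z\notin\operatorname{spec}L(s)$.

**Lemma 3.1.** (a) If $\operatorname{spr}T<1$, then $J_T(s)$ is invertible. (b) If $\sum T_iT_i^*\le1$, then $\dim J_TV\ge\dim V$ for every subspace $V$.

*Proof.* (a) The $k$-th powers of $\sum T_i\otimes\ell_i$ and $\sum T_i\otimes\ell_i^*$ have squared norm at most $\operatorname{Tr}\mathcal C_T^k(1)$. So both factors in (3.1) are invertible.

(b) Let $\|\cdot\|_2$ be the norm of $L^2(\operatorname{Tr}\otimes\tau)$. For $0<t<1$, applying the two Neumann series to the vacuum gives
$$\|J_{tT}(s)^{-1}\|_2^2=\sum_kt^{2k}\operatorname{Tr}\mathcal C_T^k(1)\le \frac d{1-t^2}.$$
The kernel projection $e$ of $J_T(s)$ satisfies $e=J_{tT}(s)^{-1}(J_{tT}-J_T)(s)\,e$. Hence $\|e\|_2\le C\sqrt{1-t}$, and so $e=0$. Now compare the traces of the left and right support projections of $J_T(s)$ restricted to $V$. ∎

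The next lemma is a case of a theorem of Miyagawa [Miy]. We include a short proof.

**Lemma 3.2.** If $q$ is a square matrix polynomial and $\sup_{y>0}(\operatorname{Tr}\otimes\tau)(q(s)^*q(s)+y)^{-1}<\infty$, then $q(s)$ is invertible.

*Proof.* Linearize $\left(\begin{smallmatrix}0&q\\q^*&0\end{smallmatrix}\right)$. This gives a Hermitian pencil $L$ with $L(s)^{-1}\in L^2$. Let $z\to0$ along the imaginary axis. Then $F$ converges, and $m$ converges to a Hermitian matrix $M$, which is invertible by (F2). In the limit, (3.2) reads $L=M^{-1}J_T$ and $\mathcal C_T(F)=F-M^2\le(1-c)F$ for some $c>0$. So $\operatorname{spr}T<1$, and Lemma 3.1(a) applies. ∎

A tuple is *irreducible* if it has no nontrivial invariant subspace. The following lemma is familiar from finitely correlated states [FNW].

**Lemma 3.3.** Let $T,T'$ be irreducible, with $\sum T_iT_i^*=1$ and $\sum T_i'T_i'^*=1$. If $O=\sum T_iOT_i'^*$ and $O\ne0$, then $O$ is a multiple of a unitary intertwining $T'$ with $T$. If $T=T'$, then $O$ is scalar.

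*Proof.* Normalize $\|O\|=1$. Let $y$ be a unit vector in the subspace $\mathcal V=\ker(1-O^*O)$. Then $1=\sum\langle T_i^*Oy,OT_i'^*y\rangle$. Equality in Cauchy–Schwarz gives $T_i'^*y\in\mathcal V$ and $T_i^*Oy=OT_i'^*y$. By irreducibility, $\mathcal V$ is the whole space and $O$ is onto. The last claim is Schur's lemma. ∎

We next reduce the Dyson equation to a scalar equation along the Perron–Frobenius direction, as in [AEK].

**Lemma 3.4.** Let $L=M^{-1}J_T$ be a Hermitian pencil, with $M$ Hermitian and $T$ irreducible. Suppose $\mathcal C_T(F)=F$, with $F>0$ and $\operatorname{Tr}F=1$. Put
$$\sigma=\operatorname{Tr}(M^{-1}F)^3,\qquad\theta=\operatorname{Tr}(g-M),\qquad D(g,z)=1+(z-A_0+\eta(g))g.$$
Near $(g,z)=(M,0)$, the set $D=0$ is a holomorphic curve parametrized by $\theta$:
$$g=\gamma(\theta)=M+\theta F+O(\theta^2),\qquad z=f(\theta)=-\sigma\theta^2+O(\theta^3).$$
The function $f$ has real Taylor coefficients. There is a holomorphic matrix function $\Gamma(g,z)$ with $\Gamma(M,0)=M^{-1}F$ such that, for all $(g,z)$ near $(M,0)$,
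$$g=\gamma(\theta)+O(\|D\|),\qquad z=f(\theta)+\operatorname{Tr}(\Gamma D).\tag{3.3}$$
Finally, $\gamma(\theta)=m(f(\theta))$ for small $\theta$ with $\operatorname{Im}\theta>0$ and $\operatorname{Im}f(\theta)>0$.

*Proof.* Put $\Delta=g-M$ and $h=Dg^{-1}=g^{-1}+\eta(g)+z-A_0$. Since $A_0=M^{-1}+\eta(M)$,
$$h=z-\mathcal B\Delta+M^{-1}\Delta M^{-1}\Delta M^{-1}+O(\|\Delta\|^3),$$
where
$$\mathcal B\Delta=M^{-1}\Delta M^{-1}-\eta(\Delta)=M^{-1}(\Delta-\mathcal C_T\Delta)M^{-1}.$$
Lemma 3.3, applied to $F^{-1/2}TF^{1/2}$, gives $\ker\mathcal B=\mathbb CF$. The map $\mathcal B$ is symmetric for the trace pairing, so $\operatorname{Tr}(F\mathcal B\Delta)=0$ for all $\Delta$.

It follows that $(g,z)\mapsto(\theta,h)$ has injective differential at $(M,0)$, and so defines local holomorphic coordinates. This gives the curve, with $f'(0)=0$ and $\gamma'(0)=F$. Pairing the expansion of $h$ with $F$ gives the expansion of $f$.

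The functions $g-\gamma(\theta)$ and $z-f(\theta)$ vanish on $h=0$, which gives (3.3). The value of $\Gamma(M,0)$ follows from $dz=\operatorname{Tr}(F\,dh)$ at the base point.

Since $h(g^*,\bar z)=h(g,z)^*$, the Taylor coefficients of $f$ are real and those of $\gamma$ are Hermitian. Hence $\operatorname{Im}\gamma(\theta)=(F+O(|\theta|))\operatorname{Im}\theta$. The last claim follows from uniqueness in (F2). ∎

**Definition.** An *edge pencil* is a Hermitian pencil $L=M^{-1}J_T$ of size $d$, with $M$ Hermitian and $T$ irreducible, such that
$$\sum T_iT_i^*=1,\qquad\operatorname{Tr}M^{-3}=-d^3.$$

The basic example is $x_1-2$. Every edge pencil satisfies
$$T_i=MA_i,\qquad MT_i^*=T_iM,\qquad\sum_{i\ge1} A_i^2=M^{-2}.\tag{3.4}$$
Lemma 3.4 applies with $F=1/d$ and $\sigma=-1$. So $f=\varphi^2$, where $\varphi(\theta)=\theta+O(\theta^2)$ has real coefficients, and $m(z)=\gamma(\varphi^{-1}(\sqrt z))$ for small $z$ in the upper half-plane. In particular $m(z)\to M$ as $z\to0$. Stieltjes inversion gives
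$$(\operatorname{Tr}\otimes\tau)\,\mathbf 1_{[-t,0]}(L(s))\sim\tfrac2{3\pi}t^{3/2}.\tag{3.5}$$

Call two edge pencils *equivalent* if their tuples $T,T'$ are unitarily conjugate. The same unitary then conjugates $(L,M)$ to $(L',M')$. Indeed, if $T=T'$, then $M'M^{-1}$ commutes with $T$ by (3.4). So $M'$ is a real multiple of $M$, and the normalization forces $M'=M$.

**Proposition 3.5.** Let $L$ be a stable Hermitian pencil for which $0$ is a right edge. Then $c^*Lc$ is an edge pencil for some constant invertible matrix $c$.

*Proof. Step 1: $m(z)$ has an invertible limit as $z\downarrow0$.* For small $z>0$, use the notation of (3.2) and put $S=F^{-1/2}TF^{1/2}$. Then $\sum S_iS_i^*\le1$ and
$$(L-z)a=bJ_S,$$
where $(a,b)$ is $(F^{1/2},m^{-1}F^{1/2})$ rescaled so that $\|a\|+\|b\|=1$. Along a sequence $z\downarrow0$, the triple $(a,b,S)$ converges. We keep the same letters for the limit, so that $La=bJ_S$.

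We have $J_S\ker a\subset\ker b$, so Lemma 3.1(b) gives $\operatorname{rank}b\le\operatorname{rank}a$. In particular $a\ne0$. Also $L(\operatorname{ran}a)\subset\operatorname{ran}b$. Stability forces $a$ to be invertible, and then $b$ as well.

Thus $m(z)\to M:=ab^{-1}$ along the sequence. Since $m$ is increasing in the gap, the full limit exists. It is Hermitian, and $L=M^{-1}J_T$ with $\operatorname{spr}T\le1$.

*Step 2: criticality.* A $T$-invariant subspace $V$ satisfies $LV\subset M^{-1}V$. So $T$ is irreducible by stability. As $L(s)$ is not invertible, $\operatorname{spr}T=1$. The Perron–Frobenius theorem gives $F\ge0$ of trace one with $\mathcal C_T(F)=F$. The range of $F$ is $T$-invariant, so $F>0$ and Lemma 3.4 applies.

*Step 3: $\sigma<0$.* For small $z>0$ we have $z=f(\theta)$ with $\theta=\operatorname{Tr}(m(z)-M)>0$. Hence the first nonzero Taylor coefficient of $f$ is positive. So $f=\varphi^k$ for some $k\ge2$, where $\varphi$ is real analytic, $\varphi(0)=0$ and $\varphi'(0)>0$.

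Suppose $k\ge3$. For small $y>0$, the two distinct points
$$\varphi^{-1}(y^{1/k}e^{\mathrm i\pi/(2k)}),\qquad\varphi^{-1}(y^{1/k}e^{5\mathrm i\pi/(2k)})$$
lie in the upper half-plane, and $f$ maps both to $\mathrm iy$. By Lemma 3.4 both equal $\operatorname{Tr}(m(\mathrm iy)-M)$, a contradiction. So $k=2$ and $\sigma<0$.

Finally take $c=(\kappa F)^{1/2}$ with $\kappa^3\sigma=-d^3$. Congruence by $c$ replaces $T$ by $c^{-1}Tc$ and $M^{-1}$ by $c^*M^{-1}c$, which gives both normalizations. ∎

## 4. Edge eigenvectors

For a Hermitian pencil $L$, let $\Pi_\rho$ be the spectral projection of $L(s)$ on $[-\rho,\rho]$. Let $\Pi$ be the spectral projection of $L(X)$ on $[-N^{-1/10},N^{-1/10}]$. Primes refer to a second pencil. Inner products are linear in the second variable.

**Proposition 4.1.** Let $L,L'$ be edge pencils, either equal or inequivalent, and let $q$ be a $d'\times d$ matrix polynomial. There is a number $\omega(q)$ such that
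$$\lim_{\rho\downarrow0}\|\Pi'_\rho(q(s)-\omega(q))\Pi_\rho\|=0,\qquad\|\Pi'(q(X)-\omega(q))\Pi\|\to0\ \text{ in probability}.$$
If $L,L'$ are inequivalent, then $\omega(q)=0$. If $L=L'$ and $q$ is constant, then $\omega(q)=\operatorname{Tr}q/d$.

*Proof.* Let the $\ell_i$ be any isometries with orthogonal ranges on a Hilbert space $\mathcal H$, and put $s_i=\ell_i+\ell_i^*$. Call $u\in\mathbb C^d\otimes\mathcal H$ *coherent* if
$$u=-\sum(T_i\otimes\ell_i)u.$$
Such a vector satisfies $\ell_i^*u=-T_iu$.

Let $u$ and $u'$ be coherent for $T$ and $T'$. The matrix of overlaps of their components, $O_{kl}=\langle u'(l),u(k)\rangle$, satisfies $O=\sum T_iOT_i'^*$. By Lemma 3.3, $O=0$ in the inequivalent case, and $O=d^{-1}\langle u',u\rangle1$ if $L=L'$.

Expand $q(s)$ with all creation operators to the left of all annihilation operators. The relations $\ell_i^*u=-T_iu$ and $\ell_i^*u'=-T_i'u'$ then give $\langle u',q(s)u\rangle=\operatorname{Tr}(bO)$, for a constant matrix $b$ depending only on $q,T,T'$. Therefore
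$$\langle u',(q(s)-\omega(q))u\rangle=0,\tag{4.1}$$
with $\omega$ as in the statement.

We claim that *every solution of $L(s)u=0$ is coherent*. Put $v=(1+\sum T_i\otimes\ell_i)u$. We must show $v=0$. The operator $V=-\sum T_i^*\otimes\ell_i$ is an isometry. By (3.1), $V^*v=v$, and hence $Vv=v$. By (3.4), this says that $Mv$ is coherent. Also by (3.4), $M^{-1}v=(1-V)M^{-1}u$, which is orthogonal to $v$. Applying (4.1) to $Mv$ gives
$$0=\langle v,M^{-1}v\rangle=\langle Mv,M^{-3}Mv\rangle=\frac{\operatorname{Tr}M^{-3}}d\|Mv\|^2=-d^2\|Mv\|^2.$$
This proves the claim.

Suppose the first limit in the proposition fails. Then on the Fock space there are bounded sequences $u_n,u_n'$ with $L(s)u_n\to0$, $L'(s)u_n'\to0$ and $|\langle u_n',(q(s)-\omega(q))u_n\rangle|\ge c>0$. In a Hilbert space ultrapower they define null vectors of $L(s)$ and $L'(s)$. This contradicts (4.1).

For the second limit, choose a continuous function $\chi$ with values in $[0,1]$, supported in $[-\rho,\rho]$ and equal to $1$ near $0$. Apply (F1) to $\chi(L')(q-\omega(q))\chi(L)$, and let $\rho\downarrow0$. ∎

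## 5. Resolvent estimates

Fix an edge pencil $L$. Let $G=(L(X)-z)^{-1}$, with $d\times d$ blocks $G_{ab}$ for $1\le a,b\le N$. Let $\operatorname{Tr}_N$ be the partial trace over $\mathbb C^N$. Put $g=N^{-1}\operatorname{Tr}_NG$ and $D=D(g,z)$. An event has *overwhelming probability* if its complement has probability $O(N^{-C})$ for every $C$. We use the Ward identity
$$\sum_b\|G_{ab}\|_{\rm HS}^2=\sum_b\|G_{ba}\|_{\rm HS}^2=\frac{\operatorname{Tr}\operatorname{Im}G_{aa}}{\operatorname{Im}z}.$$

**Lemma 5.1.** For every small $\zeta>0$ there is $c_0>0$ such that, with overwhelming probability,
$$\Lambda(z):=\max_{a,b}\|G_{ab}-\delta_{ab}M\|\le\zeta\quad\text{whenever }|z|\le c_0,\ \operatorname{Im}z\ge N^{-3/4}.$$

*Proof.* Let $L_{ab}$ be the blocks of $L(X)$, and let $G^{(a)}$ be the resolvent with block row and column $a$ removed. For $b,c\neq a$, Schur's formulas read
$$G_{aa}^{-1}=L_{aa}-z-\sum_{b,c\ne a}L_{ab}G^{(a)}_{bc}L_{ca},\qquad G_{ab}=-G_{aa}\sum_{c\ne a}L_{ac}G^{(a)}_{cb},$$
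$$G^{(a)}_{bc}=G_{bc}-G_{ba}G_{aa}^{-1}G_{ac}.$$
Block row $a$ is independent of $G^{(a)}$. The conditional mean of the double sum is $\eta(N^{-1}\operatorname{Tr}_NG^{(a)})$. This equals $\eta(g)+O(1/(N\operatorname{Im}z))$, because $G-G^{(a)}$ has rank at most $d$.

Apply the standard moment bounds for linear and quadratic forms in independent variables [EKYY, Appendix C], the Ward identity, and a net in $z$. With overwhelming probability, at every $z$ in the domain where all blocks of $G$ and of the $G^{(a)}$ are bounded by a given constant,
$$G_{ab}=O(N^{-1/10})\ \ (a\ne b),\qquad G_{aa}^{-1}=A_0-z-\eta(g)+O(N^{-1/10}).\tag{5.1}$$
At such points it follows that $G_{aa}=g+o(1)$ and $D=o(1)$.

At $z=\mathrm ic_0$ the blocks are trivially bounded. Any limit point of $g$ solves $D=0$ and has nonnegative imaginary part, which the equation makes positive. By (F2) it equals $m(\mathrm ic_0)$. So $\Lambda(\mathrm ic_0)<\zeta/2$ if $c_0$ is small and $N$ is large.

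Now let $z$ be any point of the domain with $\Lambda(z)\le\zeta$. The third Schur formula bounds the blocks of $G^{(a)}$, so (5.1) holds. By (3.3), $\|g-M\|\le C(|z|+\|D\|)^{1/2}$. Thus $\Lambda(z)<\zeta/2$ if $c_0$ is small. Continuity in $z$ completes the proof. ∎

Fix $\zeta$ and $c_0$ so small that (3.3) holds for $\|g-M\|\le3\zeta$ and $|z|\le c_0$. Set $\varepsilon=N^{-1/3}$ and $z=\varepsilon^2w$, and define
$$\mathsf G(w)=\varepsilon^2G,\qquad\mathsf g(w)=\frac{g-M}\varepsilon,\qquad Y(w)=\operatorname{Tr}\mathsf g(w)=\sum_k\frac1{\mathsf x_k-w}-\frac{\operatorname{Tr}M}\varepsilon.$$
Here the $\mathsf x_k$ are the eigenvalues of $N^{2/3}L(X)$. Note that $\|\mathsf G\|_{\rm HS}^2=\operatorname{Im}Y/\operatorname{Im}w$. For an arbitrary fixed $C_0\ge1$, we work in the region
$$\mathcal W=\{w:\ \operatorname{Re}w\ge-C_0,\ \ C_0^{-1}\le\operatorname{Im}w\le C_0,\ \ \varepsilon^2|w|\le c_0\}.$$

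For $\nu=(i,\alpha)$ put $\partial_\nu=\partial/\partial\xi_\nu$, $V_\nu=A_i\otimes e_\alpha$ and $u_\nu=\varepsilon^{1/2}\operatorname{Tr}_N(V_\nu\mathsf G)$. Then $\partial_\nu\mathsf G=-\varepsilon^{-1/2}\mathsf GV_\nu\mathsf G$. The sum $\sum_\alpha e_\alpha Be_\alpha$ equals $(\operatorname{Tr}B)1$ in the complex case and $(\operatorname{Tr}B)1+B^{\mathsf T}$ in the real case. Hence
$$\sum_\nu(\xi_\nu u_\nu-\partial_\nu u_\nu)=\varepsilon^{-2}D+\mathcal R,\tag{5.2}$$
where $\mathcal R=0$ in the complex case and $\mathcal R=\sum_{i,a,b}A_i\mathsf G_{ab}A_i\mathsf G_{ab}$ in the real case.

**Lemma 5.2.** Take a fixed number of pairs consisting of an edge pencil and a point of $\mathcal W$, including $(L,w)$. Let $\mathbf g$ be the list of their matrices $\mathsf g$, and let $y$ be the sum of their values $\operatorname{Im}Y$. Let $\Phi(\mathbf g)$ be a $C^2$ function whose $C^2$ norm is at most a fixed power of $N$. Let $\Phi^\sharp$ be its $C^2$ norm on the ball of radius $\varepsilon$ about $\mathbf g$. Then
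$$\mathbb E[(\varepsilon^{-2}D+\mathcal R)\Phi]=\mathbb E\sum_\nu u_\nu\partial_\nu\Phi+O\big(N^{-1/7}\,\mathbb E[(1+y)\Phi^\sharp]+N^{-1}\big).\tag{5.3}$$
Moreover $\|\mathcal R\|+\sum_\nu\|u_\nu\|\|\partial_\nu\mathbf g\|\le Cy$. Consequently
$$\|\mathbb E[\varepsilon^{-2}D\,\Phi]\|\le C\,\mathbb E[(1+y)\Phi^\sharp]+CN^{-1}.\tag{5.4}$$

*Proof.* The bound by $Cy$ follows from Cauchy–Schwarz, from $\|\mathsf G\|\le C_0$, and from $\sum_\alpha|\operatorname{Tr}e_\alpha B|^2\le2\|B\|_{\rm HS}^2$.

Let $h_\nu(t)$ be $u_\nu\Phi$ with $\xi_\nu$ replaced by $t$. Taylor expansion at $0$ gives
$$\|\mathbb E[\xi_\nu h_\nu(\xi_\nu)-h_\nu'(\xi_\nu)]\|\le C\,\mathbb E\Big[(1+|\xi_\nu|^3)\sup_{|t|\le|\xi_\nu|}\|h_\nu''(t)\|\Big].$$
By (5.2), it remains to sum these errors over $\nu$. All derivatives have deterministic polynomial bounds. So we may restrict to the event where Lemma 5.1 holds for all the pencils and $\max|\xi_\nu|\le N^{1/200}$.

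Let $n_a$ be the squared Hilbert–Schmidt norm of block row $a$, summed over the resolvents $G$ involved. The Ward identity gives $n_a\le CN^{2/3}$ and $\sum_an_a\le CN^{4/3}y$. If $e_\alpha$ is supported on the indices $a,b$, put
$$\psi_\nu=\|G_{ab}\|+\|G_{ba}\|+N^{-1/2+1/200}.$$
By Cauchy–Schwarz, $\sum_\nu\psi_\nu\le CN^{5/3}(1+y)$.

By the resolvent identity, replacing $\xi_\nu$ by $t$ changes the blocks indexed by $a,b$ by $O(N^{-1/2+1/200})$. It changes $n_a+n_b$ by at most a constant factor. If $a\ne b$, every term of $\operatorname{Tr}_N(V_\nu G)$ and of $\operatorname{Tr}_N((V_\nu G)^3)$ contains $G_{ab}$ or $G_{ba}$. Thus, uniformly in $t$,
$$\|u_\nu\|\le CN^{-5/6}\psi_\nu,\qquad\|\partial_\nu u_\nu\|\le CN^{-4/3},\qquad\|\partial_\nu^2u_\nu\|\le CN^{-11/6}\psi_\nu,$$
$$\|\partial_\nu\mathbf g\|\le CN^{-7/6}(n_a+n_b)\le CN^{-1/2},\qquad\|\partial_\nu^2\mathbf g\|\le CN^{-1}.$$
These bounds also hold for $a=b$, where $\psi_\nu$ is of order one. In particular $\mathbf g$ moves by less than $\varepsilon$. Therefore
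$$\sum_\nu\sup_t\|h_\nu''\|\le C\Phi^\sharp\sum_\nu\big(N^{-11/6}\psi_\nu+N^{-5/2}(n_a+n_b)\big)\le CN^{-1/6}(1+y)\Phi^\sharp.$$
Since $1/6-3/200>1/7$, this proves (5.3). ∎

The next estimate loses no power of $N$. Its proof is in the spirit of [BMP].

**Proposition 5.3.** For every $p\geq 1$, uniformly in $w\in\mathcal W$,
$$\|Y(w)\|_{L^p}\le C_p(1+|w|)^{1/2},\qquad\|\operatorname{Im}Y(w)\|_{L^p}\le C_p(1+|w|)^{-1/6}.\tag{5.5}$$
Consequently, for $K\ge1$,
$$\mathbb P\big(L(X)\text{ has an eigenvalue in }[KN^{-2/3},c_0/2]\big)\le C_pK^{-p}.\tag{5.6}$$

*Proof.* Put $R=w-\varepsilon^{-2}f(\varepsilon Y)$. To define $R$ and $\Gamma$ everywhere, multiply them by a smooth cutoff in $g$ that equals $1$ for $\|g-M\|\le2\zeta$ and $0$ for $\|g-M\|\ge3\zeta$. Write $Z=1+|R|$, $k=1+|w|$ and $y=\operatorname{Im}Y$.

The pointwise statements below hold on the event of Lemma 5.1, whose complement contributes negligibly. By (3.3),
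$$R=\varepsilon^{-2}\operatorname{Tr}(\Gamma D).\tag{5.7}$$

Let $t=\varphi(\varepsilon Y)/\varepsilon$. Then $t^2=w-R$, $|t|\asymp|Y|$ and $\operatorname{Im}t\asymp y$. Every complex number satisfies $|t|\,|\operatorname{Im}t|\le\operatorname{dist}(t^2,[0,\infty))$. Since $w$ is at bounded distance from $[0,\infty)$, we get $y|Y|\le CZ$. Together with $y\le|Y|$ and $k\le C(|Y|^2+Z)$, this gives
$$y\le CZ^{1/2},\qquad y\sqrt k\le CZ,\qquad|Y|^2\le C(k+Z).\tag{5.8}$$

Let $p\ge4$ be even, and apply (5.4) to the entries of $\Phi=\Gamma\bar R|R|^{p-2}$. As a function of $\mathsf g$, $R$ has gradient $O(1+|Y|)$ and Hessian $O(1)$. It varies by $O(1)$ on a ball of radius $\varepsilon$, since $\varepsilon|Y|\le C$. So
$$\Phi^\sharp\le C\big(Z^{p-1}+(1+|Y|^2)Z^{p-3}\big)\le C(Z^{p-1}+kZ^{p-3}).$$
By (5.7) and (5.8),
$$\mathbb EZ^p\le C\,\mathbb E\big[Z^{p-1/2}+\sqrt k\,Z^{p-2}+kZ^{p-3}\big].$$
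Hölder's inequality gives $\|Z\|_{L^p}\le Ck^{1/3}$. Now (5.8) gives (5.5).

If some $\mathsf x_l$ lies in $[j,j+1]$, then $\operatorname{Im}Y(j+\mathrm i)\ge1/2$. This has probability at most $C_pj^{-p/6}$. Summing over integers $j\ge\lfloor K\rfloor$ and increasing $p$ proves (5.6). ∎

## 6. Independent Airy limits

We attach a sign $\iota\in\{0,1,-1\}$ to each edge pencil $L$. In the complex case set $\iota=0$.

In the real case, conjugating the coefficients gives an edge pencil $\bar L$ with $\bar L(X)=L(X)^{\mathsf T}$. Set $\iota=0$ if $\bar L$ is inequivalent to $L$. Otherwise $\bar L=U^*LU$ and $\bar M=U^*MU$ for a unitary $U$. Then $U\bar U$ commutes with $T$, so it is a scalar, which we call $\iota$. From $U=\iota U^{\mathsf T}$ we get $\iota=\pm1$. If $\iota=-1$, the antiunitary $u\mapsto U\bar u$ commutes with $L(X)$ and has square $-1$, so all eigenvalues have even multiplicity.

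**Proposition 6.1.** Let $L_1,\dots,L_m$ be pairwise inequivalent edge pencils. In the real case assume also that $L_j$ is inequivalent to $\bar L_k$ for $j\ne k$. Then the eigenvalue processes of the matrices $N^{2/3}L_j(X)$ converge jointly in distribution, in the vague topology, to independent processes. The $j$-th limit is:

- Airy$_2$, if $\iota_j=0$;
- Airy$_1$, if $\iota_j=1$;
- Airy$_4$ dilated by $4^{1/3}$, with every point doubled, if $\iota_j=-1$.

*Proof.* All spectral parameters $w$ are now fixed and nonreal. For random quantities, $o(1)$ means convergence to zero in $L^1$. Uniform integrability is supplied throughout by (5.5).

*Step 1: contractions.* Let $L,\tilde L$ be equal or inequivalent edge pencils. Let $K=\mathsf G(w)$, and let $\tilde K$ be $\tilde{\mathsf G}(\tilde w)$ or its square. Write $K^{kl}$ for the $N\times N$ blocks. We claim that
$$\operatorname{Tr}(K^{kl}\tilde K^{k'l'})=\mathbf 1_{L=\tilde L}\;d^{-2}\,\delta_{kl'}\delta_{lk'}\operatorname{Tr}(K\tilde K)+o(1).\tag{6.1}$$
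The left side is $\operatorname{Tr}(\mathsf E_{l'k}K\mathsf E_{lk'}\tilde K)$. We have $\|K-\Pi K\Pi\|_{\rm HS}\le CN^{1/2}\varepsilon^2N^{1/10}\to0$, and likewise for $\tilde K$. The Hilbert–Schmidt norms of $K$ and $\tilde K$ have bounded moments. So Proposition 4.1 lets us replace each matrix unit by its value under $\omega$. This proves (6.1).

Next, differentiation gives
$$\frac1d\sum_\nu\operatorname{Tr}(M^{-1}u_\nu)\,\partial_\nu\tilde Y(\tilde w)=-\frac1d\sum_{i,\alpha}\operatorname{Tr}\big((M^{-1}A_i\otimes e_\alpha)\mathsf G\big)\operatorname{Tr}\big((\tilde A_i\otimes e_\alpha)\tilde{\mathsf G}^2\big).$$
The sum $\sum_\alpha\operatorname{Tr}(e_\alpha B)\operatorname{Tr}(e_\alpha\tilde B)$ equals $\operatorname{Tr}B\tilde B$, plus $\operatorname{Tr}B\tilde B^{\mathsf T}$ in the real case.

For inequivalent pencils, the first of these contractions contributes $o(1)$. For $L=\tilde L$, by (6.1) and (3.4), it contributes
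$$-d^{-3}\operatorname{Tr}\Big(M^{-1}\sum A_i^2\Big)\operatorname{Tr}(\mathsf G\tilde{\mathsf G}^2)+o(1)=\operatorname{Tr}(\mathsf G\tilde{\mathsf G}^2)+o(1).$$
The transposed contraction is the first contraction with $\tilde L$ replaced by its complex conjugate. Both are unchanged by unitary conjugation of $\tilde L$. Hence, for $L,\tilde L$ among $L_1,\dots,L_m$,
$$\frac1d\sum_\nu\operatorname{Tr}(M^{-1}u_\nu)\,\partial_\nu\tilde Y(\tilde w)=\mathbf 1_{L=\tilde L}\,(1+|\iota|)\,\partial_{\tilde w}\frac{Y(w)-Y(\tilde w)}{w-\tilde w}+o(1).\tag{6.2}$$

We now evaluate $\mathcal R$ in the real case. If $\iota=0$, then (6.1) for $L$ and $\bar L$ gives $\mathcal R=o(1)$. Otherwise $\mathsf G_{ab}=U^{\mathsf T}(\mathsf G_{ba})^{\mathsf T}\bar U$. Since $\operatorname{Tr}\mathsf G^2=Y'(w)$, (6.1) gives
$$\sum_{a,b}\mathsf G_{ab}A_i\mathsf G_{ab}=\frac{Y'(w)}{d^2}\sum_{k,l}\mathsf E_{kl}A_iU^{\mathsf T}\mathsf E_{kl}\bar U+o(1).$$
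The sum on the right is $U\bar A_i\bar U=\iota A_i$. So in all cases
$$d^{-1}\operatorname{Tr}(M^{-1}\mathcal R)=-\iota Y'(w)+o(1).\tag{6.3}$$

*Step 2: loop equations.* Fix $L=L_j$, and write $Y=Y_j$ and $\iota=\iota_j$. Let $\Phi$ be a smooth compactly supported function of finitely many values of $Y_1,\dots,Y_m$. List the values of $Y$ that occur, together with their conjugates, as $Y(w_l)$. Let $\partial_l\Phi$ be the corresponding Wirtinger derivatives.

Apply (5.3) to the entries of $\Gamma\Phi$ and use (5.7). The terms in which $\Gamma$ is differentiated are $O(\varepsilon y)$, because $g=M+\varepsilon\mathsf g$. The bounded matrix $\Gamma$ tends to $M^{-1}/d$ in probability, because $\zeta$ is arbitrary in Lemma 5.1. Also $R=w-Y(w)^2+o(1)$ by (5.5). Using (6.2) and (6.3), we obtain
$$\mathbb E\Big[\big(Y(w)^2-w+\iota Y'(w)\big)\Phi+(1+|\iota|)\sum_l\partial_l\Phi\;\partial_{w_l}\frac{Y(w)-Y(w_l)}{w-w_l}\Big]\longrightarrow0.\tag{6.4}$$
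The case $\operatorname{Im}w<0$ follows by conjugation.

*Step 3: identification.* By (5.5), the Nevanlinna functions $Y_1,\dots,Y_m$ are jointly tight for locally uniform convergence. Pass to a subsequential limit. Its representing measures are the vague limits of the eigenvalue counting measures, so they are integer-valued. Its values and derivatives have all moments.

The limit satisfies (6.4) with equality. By truncation we may take $\Phi=\Psi\prod_lY_j(w_l)$, where $\Psi\ge0$ is a smooth compactly supported function of values of the $Y_k$ with $k\ne j$, and $\mathbb E\Psi=1$.

Consider the probability measure $\Psi\,d\mathbb P$. If $\iota=0$ or $1$, then $Y_j$ satisfies (F5) under this measure, with $\beta=2$ or $1$ respectively. If $\iota=-1$, write $Y_j(w)=2a\hat Y(aw)$ with $a=4^{-1/3}$. Since multiplicities are even, $\hat Y$ has an integer-valued representing measure. Substitution in (6.4) shows that $\hat Y$ satisfies (F5) with $\beta=4$.

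So the $j$-th point process has the stated law under every such measure $\Psi\,d\mathbb P$. It therefore has that law under $\mathbb P$ and is independent of $(Y_k)_{k\ne j}$. This holds for each $j$ and every subsequential limit, which proves the proposition. ∎

## 7. Proofs of the main results

Fix a right edge $E$ of $P$. By Proposition 2.2, write
$$H:=(P-E)\oplus\Sigma=Q^*LQ,\qquad W=QQ^*,\qquad\kappa=\|W(s)\|+1.\tag{7.1}$$
The gap to the right of $E$ says that $H(s)^2\ge\delta H(s)$. Since $Q(s)$ has dense range, this is equivalent to
$$LWL\ge\delta L\quad\text{at }s.\tag{7.2}$$
Thus $\kappa L(s)^2\ge\delta L(s)$, so $L(s)$ has no spectrum in $(0,\delta/\kappa)$.

Apply Proposition 3.5 to the summands that are not invertible at $s$, and absorb the constant congruences into $Q$. We may then assume that
$$L=L_0\oplus\bigoplus_j(1_{n_j}\otimes L_j),\tag{7.3}$$
where $L_0(s)$ is invertible and the other $L_j$ are pairwise inequivalent edge pencils. We keep the notation (7.1) for this new factorization, for which (7.2) also holds.

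Write $n(A>t)$ for the number of eigenvalues of $A$ above $t$. Below, "with high probability" means with probability tending to one.

### 7.1. The spectral inclusion in Theorem A

For $0\le u\le1$ let $W_u=(1-u)W+u\kappa$ and $H_u=W_u^{1/2}LW_u^{1/2}$. Since $W_u(s)\ge W(s)$, (7.2) gives $H_u(s)^2\ge\delta H_u(s)$.

Apply (F1) on a finite net of values of $u$, and use the uniform continuity of $u\mapsto H_u$. With high probability, $\delta/2\notin\operatorname{spec}H_u(X)$ for all $u$. The matrices $H_0(X)$ and $H(X)$ have the same nonzero eigenvalues, and $H_1=\kappa L$. Hence
$$n(H(X)>\delta/2)=n(\kappa L(X)>\delta/2).\tag{7.4}$$

With high probability $\|Q(X)\|^2\le\kappa$. The min–max principle then gives $n(H(X)>t)\le n(\kappa L(X)>t)$ for all $t>0$. Subtracting (7.4), we see that $H(X)$ has at most as many eigenvalues in $(KN^{-2/3},\delta/2]$ as $\kappa L(X)$ has.

By (5.6) and (F1), the probability that $\kappa L(X)$ has such an eigenvalue is at most $C_pK^{-p}+o(1)$. Apply this to the finitely many right edges of $P$ and of $-P$. The rest of the complement of the spectrum is covered by (F1). ∎

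### 7.2. If $E$ is soft, then $Q(s)$ is invertible

At $s$, the gap gives
$$|H|\le\tfrac2\delta H^2-H=Q^*\big(\tfrac2\delta LWL-L\big)Q\le C\,Q^*Q.$$
If $E$ is soft, it follows that $(\operatorname{Tr}\otimes\tau)(Q^*Q+y)^{-1}$ is bounded for $y>0$. In particular $Q(s)$ is injective. It also has dense range, so comparing the traces of its support projections shows that $Q$ is square. By Lemma 3.2, $Q(s)$ is invertible.

### 7.3. Proof of Theorem B(i)

We use only that $Q(s)$ is invertible. Then $L(s)$ is not invertible, so (7.3) contains at least one edge pencil.

Let $B=W^{-1}$, so that $H-t=Q^*(L-tB)Q$. At $s$, and with high probability at $X$, $B$ is uniformly approximated by fixed polynomials in $W$. Apply Proposition 4.1 to the blocks of these polynomials and pass to the limit. We obtain a constant matrix
$$\Omega=1\oplus\bigoplus_j(\Omega_j\otimes1),\qquad\Omega_j\in M_{n_j}(\mathbb C),$$
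such that, for the spectral projections of the full pencil $L$,
$$\lim_{\rho\downarrow0}\|\Pi_\rho(B(s)-\Omega)\Pi_\rho\|=0,\qquad\|\Pi(B(X)-\Omega)\Pi\|\to0\ \text{ in probability}.\tag{7.5}$$
The first limit and (3.5) show that $\Omega_j\ge\kappa^{-1}$. Note that $\Omega$ commutes with $L$.

Let $t=\varepsilon^2x$ with $x$ fixed, and decompose $L(X)-tB(X)$ with respect to $\Pi$. On the complement of $\operatorname{ran}\Pi$ it has the same inertia as $L(X)$, and its inverse there is $O(N^{1/10})$. By (7.5), its Schur complement is
$$\Pi(L-tB)\Pi+O(t^2N^{1/10})=\Pi(L-t\Omega)\Pi+o(\varepsilon^2),$$
with the error in norm and in probability. Sylvester's law of inertia now gives, for every fixed $x'>0$ and with high probability,
$$n\big(\Omega^{-1}L(X)>\varepsilon^2(x+x')\big)\le n\big(H(X)>\varepsilon^2x\big)\le n\big(\Omega^{-1}L(X)>\varepsilon^2(x-x')\big).\tag{7.6}$$

By (7.4), the matrices $H(X)$ and $\Omega^{-1}L(X)$ have equally many eigenvalues beyond the gap. The eigenvalues of $\Omega^{-1}L(X)$ near $0$ are those of the $L_j(X)$, multiplied by the eigenvalues of $\Omega_j^{-1}$.

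Proposition 6.1 gives the joint limit of these eigenvalues. In the real case, two conjugate pencils have the same eigenvalues and are assigned to the same Airy process. By (5.6) and (F1), no eigenvalue below the gap escapes to $+\infty$ on the scale $\varepsilon^2$. So vague convergence implies convergence of the largest points, and (7.6) transfers this to $\lambda_1,\lambda_2,\dots$.

The numbers $c_{jl}$ are the eigenvalues of $\Omega_j^{-1}$. When $\iota_j=-1$, they are multiplied by $4^{1/3}$ and listed twice. The lists of two conjugate pencils are merged.

To prove (1.1), run the same Schur complement argument at $s$, with $t\uparrow0$ and the projection $\Pi_\rho$ for $\rho=|t|^{1/2}$. Here $n(\cdot)$ denotes the trace of the spectral projection, for which Sylvester's law also holds. We find that $n(H(s)>t)$ lies between the two values $n(\Omega^{-1}L(s)>t\pm o(|t|))$. Subtract $n(H(s)>0)=n(\Omega^{-1}L(s)>0)$ and use (3.5). This gives (1.1). The modification for $\iota_j=-1$ does not change the sum, since $2(4^{1/3}c)^{-3/2}=c^{-3/2}$. ∎

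Formula (1.1) implies that $E$ is soft. So **$E$ is soft if and only if $Q(s)$ is invertible.**

### 7.4. Proof of Theorem B(ii), and the end of Theorem A

We use the Fourier form of the main estimate of [CGP, §3]. For the GUE, a fixed self-adjoint matrix polynomial $q$, and $\chi\in C_c^\infty(\mathbb R)$,
$$\big|N^{-1}\mathbb E\operatorname{Tr}\chi(q(X))-(\operatorname{Tr}\otimes\tau)\chi(q(s))\big|\le C_qN^{-2}\int(1+y^4)|\hat\chi(y)|\,dy.\tag{7.7}$$

Suppose $E$ is not soft, so that $Q(s)$ is not invertible. We claim that, for some $\gamma>1/3$, with high probability there is a unit vector $v$ with $\|Q(X)v\|\le3N^{-\gamma}$.

If $Q$ has more columns than rows, this is trivial. Otherwise $Q$ is square. By Lemma 3.2, the function $(\operatorname{Tr}\otimes\tau)(Q(s)^*Q(s)+y)^{-1}$ diverges as $y\downarrow0$. By (F4) it is asymptotic to $Cy^{-\alpha}$ for some $\alpha\in(0,1]$. By Karamata's Tauberian theorem, the spectral measure of $|Q(s)|$ gives mass at least $ca^{2-2\alpha}$ to $[0,a]$ for small $a$.

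Choose $a=N^{-\gamma}$ with $1/3<\gamma<1/(3-\alpha)$. Then $\gamma<1/2$ and $N^{-2}a^{-4}=o(a^{2-2\alpha})$. Apply (7.7) to $\left(\begin{smallmatrix}0&Q\\Q^*&0\end{smallmatrix}\right)$ and a bump function of scale $a$, equal to $1$ on $[-a,a]$ and supported in $[-2a,2a]$. The least singular value $\sigma_{\min}$ of $Q(X)$ then satisfies $\mathbb P(\sigma_{\min}\le2a)\ge c/N$.

On the set $\max\|X_i\|\le3$, whose complement has exponentially small probability, $\sigma_{\min}$ is a $CN^{-1/2}$-Lipschitz function of $\xi$. Gaussian concentration gives $\mathbb P(\sigma_{\min}>3a)\le CNe^{-cNa^2}+o(1)\to0$. This proves the claim.

Suppose $\lambda_1<E$, and put $b=\min(1,E-\lambda_1)$. Then $H(X)$ has no eigenvalue in $(-b,\delta/2)$, so $(H+b)(H-\delta/2)\ge0$. Testing on $v$ gives, with high probability,
$$b\delta/2\le\|Hv\|^2+|\langle v,Hv\rangle|\le C\|Qv\|^2\le CN^{-2\gamma}.$$
This is the bound in Theorem B(ii). It rules out the convergence in (i), where the top point is negative with positive probability.

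Finally, $\|q(X)\|$ is the top eigenvalue of $\left(\begin{smallmatrix}0&q\\q^*&0\end{smallmatrix}\right)(X)$. Section 7.1 bounds it from above, and the two parts of Theorem B bound it from below. This proves the tightness assertion of Theorem A. ∎

### 7.5. Proof of Corollary C

(i) We have $E-A_0=(\mathrm{id}\otimes\tau)(E-P(s))\ge0$. By faithfulness of $\tau$, a null vector of $E-A_0$ is killed by $E-P(s)$, and hence by every $A_i$ with $i\geq1$. So $E-A_0>0$.

With $Q=(E-A_0)^{1/2}$ we get $P-E=Q^*(-1+\sum B_ix_i)Q$, where the $B_i$ are Hermitian. Decompose the tuple $B$ into irreducible summands. Each gives a stable pencil, because the constant term is $-1$. Since $Q$ is invertible, Section 7.3 applies.

(ii) A square matrix over $\mathbb C\langle x\rangle$ is *full* if it does not factor through a smaller size. By Cohn's factorization theorem [Coh, §3.2], every full matrix has a well-defined length, namely its number of irreducible factors. The length is additive under products and direct sums, is invariant under $*$, and vanishes exactly on invertible matrices.

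Here $H$ is full of length one. So $Q$ is square, and $1=2\operatorname{length}Q+\operatorname{length}L$. Thus $Q$ is invertible over $\mathbb C\langle x\rangle$, and (7.3) contains exactly one edge pencil $L_1$, with $n_1=1$. Section 7.3 gives a single rescaled Airy process. This completes the complex case.

In the real case we must show that $\iota_1=1$. The matrix $H(X)$ is real. Take a real unit eigenvector $v$ for the eigenvalue $\lambda_1-E$, which is $O(\varepsilon^2)$ in probability. Then $\|L(X)Q(X)v\|=O(\varepsilon^2)$. So $Q(X)v=u+o(1)$, where $u$ lies in the range of the projection $\Pi$ of $L_1$. Since $Q^{-1}$ is a matrix polynomial, there is a fixed matrix polynomial $q$ with
$$1=v^{\mathsf T}v=\langle\bar u,q(X)u\rangle+o(1).$$
The vector $\bar u$ lies in the range of the projection $\Pi$ of $\bar L_1$.

If $\iota_1=0$, Proposition 4.1 makes the right side $o(1)$. If $\iota_1=-1$, it makes the right side $\omega(Uq)\langle U\bar u,u\rangle+o(1)$. This is again $o(1)$, because $U$ is antisymmetric. Both cases are impossible, so $\iota_1=1$ and $\beta=1$. ∎
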